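# Nonabelian Hodge theory on singular varieties, and a normal surface whose fundamental group is not Kähler

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a normal projective surface with simple elliptic singularities whose fundamental group is not commensurable with that of any compact Kähler manifold or any smooth complex algebraic variety. This answers a question of Arapura, Dimca and Hain. We also prove that the nonabelian Hodge correspondence holds on every normal, and even every seminormal, projective variety. It was previously known for klt singularities.

## 1. Introduction

Daskalopoulos, Mese and Wilkin [DMW] used harmonic maps to describe the irreducible representations of a finitely presented group by Higgs pairs on a 2-complex. Their Higgs pairs have no holomorphic structure. On the other hand, every finitely presented group is the fundamental group of a singular projective variety (Simpson [S2]), even of a surface with simple normal crossings (Kapovich–Kollár [KK]). This raises two questions. On which singular varieties does the holomorphic theory of Higgs bundles hold? And which singularities produce groups that smooth varieties cannot? We work over $\mathbb C$.

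### Fundamental groups

The varieties in [S2, KK] are not normal. Fundamental groups of normal varieties obey many of the restrictions known in the smooth case, including those on solvable groups [AN] and on Malcev Lie algebras and jump loci [ADH]. Arapura, Dimca and Hain ask in the introduction to [ADH] for a group "which is the fundamental group of a normal variety, but not the fundamental group of a smooth variety". Klt singularities give no such group, because resolving them does not change the fundamental group (Takayama [Ta]).

**Theorem A.** *There is a normal projective surface $X$ with the following properties.*

1. *Every singularity of $X$ is analytically isomorphic to the simple elliptic singularity $c^2=b^4-a^4$.*
2. *The group $\Gamma=\pi_1(X)$ is torsion-free and linear.*
3. *No finite-index subgroup of $\Gamma$ is the fundamental group of a compact Kähler manifold, or of a smooth algebraic variety, complete or not.*

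These singularities are log canonical hypersurface singularities. So new groups appear as soon as one passes from klt to log canonical, and already in dimension two.

### Higgs bundles

Simpson's correspondence [S1] was extended to projective klt varieties by Greb, Kebekus, Peternell and Taji [GKPT], and to compact Kähler klt spaces by Zhang, Zhang and Zhang [ZZZ]. For general singularities, [S2] gives a correspondence with Higgs bundles on a simplicial resolution. The Higgs fields in [GKPT] take values in reflexive differentials, and in that setting its authors expect klt to be the largest natural class for their results. We show that with Kähler differentials the restriction disappears.

Let $X$ be a connected reduced projective scheme, possibly reducible, with an ample divisor $H$. Let $\overline\Omega_X$ be $\Omega^1_X$ modulo the sections that vanish on $X_{\rm reg}$. A *Higgs bundle* is a vector bundle $E$ with a section $\theta$ of $\operatorname{End}E\otimes\overline\Omega_X$ such that $\theta\wedge\theta=0$ on $X_{\rm reg}$. On a normal variety, slope (semi)stability is tested on the subsheaves that are generically $\theta$-invariant.

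Let $\operatorname{Higgs}(X)$ be the category of Higgs bundles whose pullback to the normalization of each irreducible component is $H$-semistable and satisfies
$$\operatorname{ch}_1(E)\cdot H^{n-1}=\operatorname{ch}_2(E)\cdot H^{n-2}=0 .$$
Here $n$ is the dimension of the component, and conditions involving a negative power of $H$ are omitted.

Recall that $X$ is *seminormal* if and only if, on every analytic open subset, each continuous function that is holomorphic on the regular locus is holomorphic [GT]. Normal varieties and normal crossing varieties are seminormal, and every variety is homeomorphic to its seminormalization.

**Theorem B.** *If $X$ is seminormal, then $\operatorname{Higgs}(X)$ is equivalent, as a tensor category, to the category of finite-dimensional complex representations of $\pi_1(X)$. After pullback to a resolution, the equivalence is Simpson's. If $X$ is normal, stable Higgs bundles correspond to irreducible representations.*

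Seminormality cannot be dropped: a cuspidal cubic is simply connected and has $\operatorname{Pic}^0=\mathbb C$. Nor can reflexive differentials be used: the projective cone over a smooth plane cubic is simply connected and has a nonzero reflexive 1-form.

Together with [KK], Theorem B gives a holomorphic counterpart of the correspondence in [DMW], valid for all representations.

**Corollary C.** *For every finitely presented group $G$ there is a projective surface $X$ with simple normal crossings such that $\operatorname{Rep}_{\mathbb C}(G)\simeq\operatorname{Higgs}(X)$.*

Theorem A is proved in §§2–3 and Theorem B in §§4–6. The two proofs are independent.

## 2. Construction of the surface

We take a branched cover $Z$ of a ball quotient, with the branch curves in a special position. This position makes $Z$ singular and gives it a rational map to an elliptic curve that $\pi_1(Z)$ does not detect. We then enlarge the group by abelian schemes whose monodromy prevents the branch curves from moving. A smooth variety with the enlarged group will have to dominate $Z$, and will therefore have too many 1-forms.

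### 2.1. A base change lemma

**Lemma 2.1.** *Let $f:W\to B$ be a morphism from a smooth projective surface onto a smooth curve of genus at least two. Assume that each fibre is connected and has a component of multiplicity one. Let $q:C\to B$ be a finite surjection from a smooth connected curve. Then*
$$\pi_1(W\times_BC)\longrightarrow\pi_1(W)\times_{\pi_1(B)}\pi_1(C)$$
*is an isomorphism, even if $W\times_B C$ is singular.*

*Proof.* Let $\widehat B$ and $\widehat C$ be the universal covers, which are discs. The kernels of the surjections $\pi_1(W)\to\pi_1(B)$ and $\pi_1(W\times_BC)\to\pi_1(C)$ are $\pi_1(W\times_B\widehat B)$ and $\pi_1(W\times_B\widehat C)$. It suffices to show that the natural map between these two groups is an isomorphism.

Let $S\subset B$ be a finite set containing the critical values of $f$ and $q$. Let $F$ be the fibre over a base point outside $S$. The preimage $T$ of a small disc about a point of $S$ retracts onto the central fibre. A component of multiplicity one provides a section over the disc, so the fundamental group of a nearby fibre surjects onto $\pi_1(T)$. Call the kernel the *vanishing subgroup*.

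Exhaust $\widehat B$ by discs and apply van Kampen's theorem. We get $\pi_1(W\times_B\widehat B)=\pi_1(F)/N$. Here $N$ is normally generated by the vanishing subgroups, transported to $F$ along all paths in $B\setminus S$.

Now let $T'\subset W\times_BC$ be the preimage of a small disc about a point of $q^{-1}(S)$. It retracts onto its central fibre, which maps homeomorphically onto the central fibre of the corresponding $T$. So $T'\to T$ is a homotopy equivalence, and the two have the same vanishing subgroup. All paths in $B\setminus S$ lift to $C\setminus q^{-1}(S)$. Hence $\pi_1(W\times_B\widehat C)$ is also $\pi_1(F)/N$. ∎

### 2.2. The ball quotient

Let $P=\overline{\mathcal M}_{0,5}$ be the blowup of $\mathbb P^1\times\mathbb P^1$, with coordinates $(x,y)$, at $(0,0)$, $(1,1)$ and $(\infty,\infty)$. Assign orders to its ten boundary curves as follows:

* order 8 to $x=1$, $y=1$, and the exceptional curves over $(0,0)$ and $(\infty,\infty)$;
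* order 4 to $x=0$, $x=\infty$, $y=0$, $y=\infty$, $x=y$, and the exceptional curve over $(1,1)$.

These are the numbers $(1-\mu_j-\mu_k)^{-1}$ for the weights $\mu=(3,4,3,3,3)/8$ on the five points $(0,1,\infty,x,y)$. By Deligne–Mostow [DM], the resulting orbifold is the quotient of the complex 2-ball by a cocompact lattice in $\mathrm{PU}(2,1)$.

All the orders are divisible by 4, so this lattice surjects onto $H_1(\mathcal M_{0,5},\mathbb Z/4)$. Choose a torsion-free normal subgroup $\Lambda$ of finite index contained in the kernel, and put $M=\Lambda\backslash\mathbb B^2$. Then $M\to P$ is a finite Galois cover, branched exactly along the boundary with the stated orders. The functions $x$, $x-1$, $y$, $y-1$ and $x-y$ are fourth powers in $\mathbb C(M)$.

Put $t_1=x$ and $t_2=y$, and let
$$M\xrightarrow{\,p_i\,}B_i\xrightarrow{\,t_i\,}\mathbb P^1$$
be the Stein factorizations.

Over a point other than $0,1,\infty$, the fibre of $t_i$ in $P$ is smooth and transverse to the boundary. So over such a point $p_i$ is smooth and $B_i\to\mathbb P^1$ is unramified.

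Over each of $0,1,\infty$, the fibre in $P$ consists of a curve of order 4 and a curve of order 8. Every connected component of its preimage in $M$ surjects onto it, so the ramification indices of $B_i\to\mathbb P^1$ there divide 4. They equal 4, because $t_i$ and $t_i-1$ are fourth powers on $B_i$.

It follows that every fibre of $p_i$ has a component of multiplicity one. Also, $B_i$ dominates the Fermat quartic. Hence it has genus at least three, and $16$ divides $\deg(B_i\to\mathbb P^1)$.

### 2.3. The singular surface $Z$

Define covers $q_i:C_i\to B_i$ by adjoining
$$b=(x+1)^{1/4}\ \text{ to }\mathbb C(B_1),\qquad c=(y+1)^{1/2}\ \text{ to }\mathbb C(B_2).$$
On $B_i$, the function $t_i+1$ has simple zeros and poles of order 4. So $q_i$ is totally ramified over $t_i=-1$ and unramified elsewhere. Set
$$W=M\times_{B_1}C_1,\qquad Z=W\times_{B_2}C_2 .$$

The surface $W$ is a cyclic cover of $M$ branched along smooth fibres of $p_1$, so it is smooth and connected. The surface $Z$ is a double cover of $W$ branched along $y=-1$. Choose $a\in\mathbb C(M)$ with $a^4=x-y$. Then in $\mathbb C(Z)$,
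$$c^2=b^4-a^4. \tag{1}$$

In $P$, the curve $y=-1$ is transverse to the branch divisor of $W\to P$ away from the point $(-1,-1)$. At the points of $W$ over $(-1,-1)$, the functions $a,b$ are local coordinates. So $Z$ is singular exactly over $(-1,-1)$, and (1) is its local equation there. In particular $Z$ is normal and irreducible.

The fibration $W\to B_2$ satisfies the hypotheses of Lemma 2.1. Its general fibre is a totally ramified cover of a fibre of $p_2$, so all its fibres are connected. Moreover, no component of a fibre of $p_2$ lies in the branch locus of $W\to M$. Applying the lemma twice gives
$$\Pi:=\pi_1(Z)=\{(\lambda,\gamma_1,\gamma_2)\in\Lambda\times\pi_1(C_1)\times\pi_1(C_2):\ p_{i*}\lambda=q_{i*}\gamma_i,\ i=1,2\}. \tag{2}$$
In particular, $\Pi$ surjects onto each $\pi_1(C_i)$.

**Lemma 2.2.** *Let $Z'\to Z$ be a connected finite étale cover, and let $\widetilde Z'\to Z'$ be a resolution. Then $b_1(\widetilde Z')>b_1(Z')$.*

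*Proof.* By (1), the pair $(w,v)=(b/a,c/a^2)$ defines a rational map $h$ from $\widetilde Z'$ to the elliptic curve $E_0: v^2=w^4-1$. It is a morphism, because its source is smooth and its target has genus one.

Near a singular point of $Z'$, the map $h$ is invariant under the scaling $(a,b,c)\mapsto(ra,rb,r^2c)$. So it takes every general value in every neighbourhood of that point. It is therefore nonconstant on some exceptional curve, and $h^*H^1(E_0,\mathbb Q)$ restricts nontrivially to that curve.

On the other hand, $H^1(Z',\mathbb Q)$ injects into $H^1(\widetilde Z',\mathbb Q)$, because the fibres of the resolution are connected. Its image restricts to zero on every exceptional curve. ∎

### 2.4. Abelian schemes

**Lemma 2.3.** *For $i=1,2$ there is a projective abelian scheme $A_i\to C_i$ whose monodromy representation $V_i=H_1(\text{fibre},\mathbb Z)$ has the following properties.*

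1. *$V_i\otimes\mathbb C$ has a rank-two summand $U_i$ whose projectivization is the Fuchsian representation uniformizing $C_i$.*
2. *The coinvariants of $V_i\otimes\mathbb Q$ under any finite-index subgroup of $\pi_1(C_i)$ vanish.*

*Proof.* The function $s=(t_i+1)^2/4t_i$ defines a cover $C_i\to\mathbb P^1$ branched only over $0,1,\infty$. The ramification indices are $(8,8,4)$ for $i=1$ and $(4,8,4)$ for $i=2$.

Over $\mathbb P^1\setminus\{0,1,\infty\}$, consider the curves
$$w^N=u^j(u-1)^k(u-s)^l,\qquad (N;j,k,l)=\begin{cases}(8;5,5,2)& i=1,\\ (16;9,11,3)& i=2.\end{cases}$$
Take the part of their Jacobians on which the group $\boldsymbol\mu_N$ of $N$-th roots of unity acts through primitive characters.

We use the classical description of its monodromy (see [DM], [CW]). The complex homology is the sum of the Galois conjugates of a rank-two hypergeometric local system. The local exponents of that system lie in $\frac1N\mathbb Z$. Its local monodromies at $0$ and $1$ have 1 as an eigenvalue. Its exponent differences at $0,1,\infty$ are
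$$1-\frac{j+l}N,\qquad 1-\frac{k+l}N,\qquad \frac{j+k}N-1 .$$
In our two cases these are $(\frac18,\frac18,\frac14)$ and $(\frac14,\frac18,\frac14)$. By Schwarz's theorem, the projective monodromy uniformizes the triangle orbifold of type $(8,8,4)$, respectively $(4,8,4)$. The curve $C_i$ is an orbifold-étale cover of this orbifold.

Pull the family back to $C_i$. The local monodromy becomes trivial over $s=0,1$. At all the points over $s=\infty$, it is one and the same element of $\boldsymbol\mu_N$. The number of these points is
$$\tfrac12\deg(q_i)\deg(B_i\to\mathbb P^1),$$
which is divisible by 16. So we can cancel these local monodromies by twisting the family by a $\boldsymbol\mu_N$-valued character of the fundamental group of the punctured curve. A polarized abelian scheme over a punctured curve with trivial local monodromy extends over the punctures. This gives $A_i$ and proves the first assertion.

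The representation $U_i$ is irreducible on every finite-index subgroup, and hence so are its Galois conjugates. This proves the second assertion. ∎

### 2.5. The surface $X$

Let $\mathcal A\to Z$ be the pullback of $A_1\times A_2\to C_1\times C_2$. It is a torus bundle with a section, so
$$\Gamma:=\pi_1(\mathcal A)=V\rtimes\Pi,\qquad V=V_1\oplus V_2 .$$
By (2), $\Gamma$ is torsion-free and embeds in $(V\rtimes\mathrm{GL}(V))\times\Lambda\times\pi_1(C_1)\times\pi_1(C_2)$. Hence it is linear.

Let $X\subset\mathcal A$ be a surface cut out by general very ample divisors. The variety $\mathcal A$ is a local complete intersection. For a projective local complete intersection of dimension at least three, passing to a general hyperplane section preserves the fundamental group [GM, Part II, §1.2]. So $\pi_1(X)=\Gamma$.

By Bertini's theorem, $X$ is smooth away from the fibres over $\operatorname{Sing}Z$, and the linear section defining $X$ is transverse to those fibres. So $X\to Z$ is a local analytic isomorphism at each point over $\operatorname{Sing}Z$. This proves parts 1 and 2 of Theorem A.

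## 3. Proof of Theorem A(3)

Suppose that $\Gamma'\subset\Gamma$ has finite index and that $\Gamma'=\pi_1(Y)$, where $Y$ is a compact Kähler manifold or a smooth variety.

In the Kähler case put $\overline Y=Y$. In the algebraic case we may assume that $Y$ is quasi-projective. This follows from Chow's lemma and resolution of singularities, since a proper birational morphism of smooth varieties preserves $\pi_1$. After multiplying by $\mathbb P^2$ and applying the quasi-projective Lefschetz theorem [GM], we may also assume that $Y$ is a surface. Let $\overline Y$ then be a smooth projective compactification with simple normal crossing boundary.

Write $\rho:\Gamma'\to\Lambda$ and $\varphi_i:\Gamma'\to\pi_1(C_i)$ for the projections. Homomorphisms induced by maps are understood up to conjugation in the target. We call a map *$\pm$holomorphic* if it is holomorphic or antiholomorphic.

### Step 1. Each $\varphi_i$ is induced by a $\pm$holomorphic map $g_i:\overline Y\to C_i$.

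This step is in the spirit of [Ar2]. We use the theorem of Beauville [Be] and Arapura [Ar1]. It says that every positive-dimensional irreducible component through 1 of
$$\{\chi\in\operatorname{Hom}(\pi_1(Y),\mathbb C^*):H^1(Y,\mathbb C_\chi)\ne0\}$$
equals $f^*\operatorname{Hom}(\pi_1(R),\mathbb C^*)$ for some map $f:Y\to R$ onto a smooth curve of negative Euler characteristic. The map $f$ has connected general fibre $F$. It is holomorphic, and algebraic in the algebraic case.

The group $\varphi_i(\Gamma')$ is a surface group of genus at least two, so all its characters have nonzero $H^1$. Hence there is an $f$ as above such that all these characters come from $R$.

Let $N\subset\Gamma'$ be the image of $\pi_1(F)$. It is a finitely generated normal subgroup. The quotient $\Gamma'/N$ is the orbifold fundamental group of the base of $f$, which is a nonelementary Fuchsian group. We make two observations.

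* The group $\varphi_i(N)$ is finitely generated and normal in $\varphi_i(\Gamma')$. It lies in the commutator subgroup, so it has infinite index. In a surface group of genus at least two, this forces $\varphi_i(N)=1$.
* A nonelementary Fuchsian group has no nontrivial abelian normal subgroup. Hence $V\cap\Gamma'\subset N$.

So the projection $\Gamma\to V_i\rtimes\pi_1(C_i)$ maps $N$ onto a finite-index subgroup of $V_i$. This gives a monodromy-equivariant surjection $H_1(F,\mathbb Q)\to V_i\otimes\mathbb Q$. Thus, over a dense Zariski open set $R^\circ\subset R$, the local system defined by $U_i^*$ embeds in the local system with fibre $H^1(F,\mathbb C)$.

If $F$ is a punctured curve with smooth completion $\overline F$, then $H^1(F)/H^1(\overline F)$ has finite monodromy. Since $U_i^*$ is irreducible with infinite monodromy, it then lies in $H^1(\overline F)$. So in both cases $U_i^*$ is an irreducible local subsystem of a polarized variation of Hodge structure on $R^\circ$. By [De, §§1.12–1.13], every such subsystem underlies a polarized complex variation of Hodge structure.

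The monodromy of $U_i^*$ is not unitary. So this variation has two Hodge lines, on which the polarization has opposite signs. The null lines of the polarization form an invariant circle in $\mathbb P(U_i^*)\cong\mathbb P(U_i)$, which must be the limit circle of the Fuchsian group.

The Hodge filtration therefore gives an equivariant holomorphic map from the universal cover of $R^\circ$ to one of the two discs bounded by this circle. The quotients of these discs by $\pi_1(C_i)$ are $C_i$ and its complex conjugate. We obtain a $\pm$holomorphic map $R^\circ\to C_i$ inducing the homomorphism determined by $\varphi_i$.

Since $C_i$ is compact and hyperbolic, this map extends to the smooth completion of $R^\circ$. Its composition with $f$ extends to $\overline Y$, because a rational map from a smooth variety to a curve of positive genus is a morphism. This is $g_i$.

### Step 2. The map $(g_1,g_2):\overline Y\to C_1\times C_2$ is surjective.

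The kernel of $q_{i*}:\pi_1(C_i)\to\pi_1(B_i)$ is nontrivial. Otherwise $q_i$ would lift to a holomorphic homotopy equivalence onto a finite étale cover of $B_i$, and would be unramified. By (2), $\Gamma'$ therefore contains a subgroup $\mathbb Z^2$ on which $(\varphi_1,\varphi_2)$ is injective.

Conjugating the factors if necessary, regard $(g_1,g_2)$ as holomorphic. If it were not surjective, it would factor through the normalization of its image. That is a curve of genus at least two, whose fundamental group contains no $\mathbb Z^2$. This is a contradiction.

It follows that $G=(q_1g_1,q_2g_2):\overline Y\to B_1\times B_2$ is surjective. By (2), it induces $(p_1,p_2)_*\circ\rho$ on $\pi_1(Y)$.

### Step 3. The homomorphism $\rho$ factors through $\pi_1(\overline Y)$.

Only the algebraic case needs proof, so $\overline Y$ is a surface. (Compare the boundary arguments in [LPT].) Let $D=\bigcup D_j$ be the union of the boundary components whose meridian $m_j$ satisfies $\rho(m_j)\neq1$. Then $\rho$ factors through $\pi_1(\overline Y\setminus D)$. Suppose that $D\ne\emptyset$.

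The lattice $\Lambda$ is torsion-free and cocompact. So $\rho(m_j)$ has translation length $\ell_j>0$ on the ball, and its centralizer in $\Lambda$ is infinite cyclic.

Remove from $D_j$ small discs about its intersection points with the other components of $D$. Let $S_j\subset\overline Y\setminus D$ be the normal circle bundle over what remains. The meridian $m_j$ is central in $\pi_1(S_j)$, so $\rho(\pi_1(S_j))$ is infinite cyclic. This has two consequences.

First, $G_*$ kills $m_j$. So $G_*\pi_1(S_j)$ is finite, and hence trivial. Since $\pi_1(S_j)\to\pi_1(D_j)$ is onto, $G|_{D_j}$ lifts to the bidisc and is constant. Thus the generically finite map $G$ contracts $D$. By the Hodge index theorem, the matrix $(D_j\cdot D_k)$ is negative definite.

Second, in $H_1(S_j,\mathbb Z)$ we have Mumford's relation [Mu]
$$(D_j^2)\,m_j+\sum_z m_z=0 .$$
Here $z$ runs over the points where $D_j$ meets another component of $D$, and $m_z$ is a meridian of that component. On an infinite cyclic subgroup of $\Lambda$, translation length is the absolute value of a homomorphism to $\mathbb R$. Applying this homomorphism to the relation gives
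$$-(D_j^2)\,\ell_j\le\sum_{k\ne j}(D_j\cdot D_k)\,\ell_k .$$
So $L=\sum\ell_jD_j$ satisfies $L\cdot D_j\ge0$ for all $j$. Then $L^2\geq0$, which contradicts negative definiteness.

### Step 4. The manifold $\overline Y$, or its complex conjugate, maps holomorphically onto $Z$.

By Eells–Sampson [ES], $\rho$ is induced by a harmonic map $u:\overline Y\to M$. Since $B_1\times B_2$ is aspherical, $(p_1,p_2)\circ u$ is homotopic to $G$.

A surjective holomorphic map from a compact Kähler manifold is injective on real cohomology. So $G^*$, and therefore $u^*$, is nonzero on $H^4$. Hence $u$ has real rank four at some point.

Siu's theorem [Siu] says that a harmonic map from a compact Kähler manifold to a compact ball quotient is $\pm$holomorphic if it has real rank at least four somewhere. After replacing $\overline Y$ by its conjugate if necessary, $u$ is holomorphic.

The maps $p_iu$ and $q_ig_i$ are homotopic surjective harmonic maps to the hyperbolic surface $B_i$. Homotopic harmonic maps from a compact manifold to a negatively curved manifold coincide unless their image is a point or a closed geodesic [Ha]. So $p_iu=q_ig_i$, and in particular $g_i$ is holomorphic. We obtain a holomorphic map
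$$\Psi=(u,g_1,g_2):\overline Y\to Z .$$
It is surjective, because $u$ is surjective and $Z$ is an irreducible surface.

### Step 5. The contradiction.

Let $Z'\to Z$ be the connected covering corresponding to $\Psi_*\pi_1(Y)\subset\Pi$. The map $\Psi$ lifts to $Z'$. The image of the lift is a compact two-dimensional analytic subset of the connected normal surface $Z'$, so it is all of $Z'$. In particular, the covering is finite.

The three components of $\Psi_*$ are conjugate to $\rho$, $\varphi_1$ and $\varphi_2$. By (2), the kernel of $\Psi_*:\Gamma'\to\Pi$ is therefore $V\cap\Gamma'$. By Lemma 2.3(2), this subgroup maps to zero in $H_1(\Gamma',\mathbb Q)$. Hence
$$b_1(Y)=b_1(Z').$$

On the other hand, there is a dominant meromorphic map $\overline Y\dashrightarrow\widetilde Z'$, and it pulls back holomorphic 1-forms injectively. Hodge theory and Lemma 2.2 give
$$b_1(Y)\ge b_1(\overline Y)\ge b_1(\widetilde Z')>b_1(Z').$$
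This contradiction proves Theorem A. ∎

## 4. The correspondence on smooth varieties

We now turn to Theorem B, and the notation starts afresh.

Let $T$ be a smooth projective variety, possibly disconnected. A harmonic bundle on $T$ has operators $D'$ and $D''$ with
$$D'^2=D''^2=D'D''+D''D'=0 .$$
The sum $D=D'+D''$ is its flat connection, and $D''$ is its Higgs operator. The Kähler identities show that a section $s$ with $D'D''s=0$ satisfies $D's=D''s=0$.

A *Simpson datum* is a direct sum $K=K_1\oplus\dots\oplus K_l$ of harmonic bundles, together with a strictly upper triangular $\operatorname{End}K$-valued 1-form $\eta$ such that
$$D'\eta=0,\qquad D''\eta+\eta\wedge\eta=0 .$$
It determines a flat bundle $(K,D+\eta)$ and a Higgs bundle $(K,D''+\eta)$. Simpson data are preserved by pullbacks, duals and tensor products.

We use the correspondence in the form in which Simpson proves it [S1, Theorems 1 and 2, Lemma 2.2 and §3].

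**Theorem 4.1 (Simpson).** *Every flat bundle on $T$ is isomorphic to $(K,D+\eta)$ for some Simpson datum. For any polarization, the objects of $\operatorname{Higgs}(T)$ are, up to isomorphism, exactly the bundles $(K,D''+\eta)$. The correspondence pairs these two objects.*

Decompose the operators by type:
$$D''+\eta=\bar\partial_E+\theta,\qquad D'=\partial+\theta' .$$
Here $\theta$ has type $(1,0)$ and $\theta'$ has type $(0,1)$. The operators $D'$ and $D''+\eta$ have square zero and anticommute. Separating these identities by type shows that
$$\nabla_\lambda=\partial+\bar\partial_E+\lambda^{-1}\theta+\lambda\theta'$$
is flat for every $\lambda\in\mathbb C^*$. Note that $\nabla_1=D+\eta$.

**Lemma 4.2.** *For a smooth global section $s$ of a Simpson datum, $(D+\eta)s=0$ if and only if $(D''+\eta)s=0$. In that case $\nabla_\lambda s=0$ for all $\lambda$.*

*Proof.* Assume either equation. We show by descending induction that each component satisfies $D's_k=0$. The form $(\eta s)_k$ involves only the $s_j$ with $j>k$, so it is $D'$-closed. Applying $D'$ to the $k$-th component of the equation gives $D'D''s_k=0$. Hence $D's_k=0$.

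So $D's=0$, and both equations hold. Separating types, $s$ is killed by each of $\partial$, $\theta'$, $\bar\partial_E$ and $\theta$. ∎

## 5. Descent to a seminormal variety

Let $X$ be seminormal and projective. Let $\pi:Y\to X$ be a projective resolution that is an isomorphism over $X_{\rm reg}$. If $X$ is reducible, then $Y$ is disconnected.

The next proof uses the loop group factorization of Dorfmeister, Pedit and Wu [DPW]. The related period map of Daniel [Da] was used in [ZZZ] to descend polystable Higgs bundles in the klt setting.

**Proposition 5.1.** *Let $(K,\eta)$ be a Simpson datum on $Y$. Let $\mathcal V$ be a continuous vector bundle on $X$, with an identification $\pi^*\mathcal V=K$ of continuous bundles. The following are equivalent.*

(a) *$\mathcal V$ has local frames whose pullbacks are $\nabla_1$-flat.*

(b) *$\mathcal V$ has local frames whose pullbacks are $\bar\partial_E$-holomorphic, and in which $\theta$ is the pullback of a matrix of holomorphic Kähler differentials on $X$.*

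(c) *For every smooth projective $T$ and all morphisms $f_1,f_2:T\to Y$ with $\pi f_1=\pi f_2$, the isomorphism $f_1^*K\to f_2^*K$ given by $\mathcal V$ is parallel for every $\nabla_\lambda$.*

*Proof.* In frames pulled back from $X$, the isomorphism in (c) is the identity matrix. So it is flat if (a) holds, and it is a morphism of Higgs bundles if (b) holds. In either case, Lemma 4.2 applied to $\operatorname{Hom}(f_1^*K,f_2^*K)$ gives (c).

Now assume (c). We will use the fact that a function is locally constant if its pullback by a proper surjection is locally constant.

*Flat frames.* Fix $x\in X$ and a basis $e$ of $\mathcal V_x$, and put $F=\pi^{-1}(x)$. Regard $e$ as a frame of $K|_F$. Apply (c) with $f_1$ mapping onto $F$ and $f_2$ constant. This shows that, for every $\lambda$, the frame $e$ consists of sections over $F$ of the local system $\ker\nabla_\lambda$.

Choose an open neighbourhood $N$ of $F$ that deformation retracts onto $F$. Then $e$ extends uniquely to a $\nabla_\lambda$-flat frame $e_\lambda$ on $N$. It is obtained by parallel transport, so it is smooth on $N\times\mathbb C^*$ and holomorphic in $\lambda$.

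For $(y,y')\in N\times_XN$, both $e_\lambda(y)$ and $e_\lambda(y')$ are bases of $\mathcal V_{\pi(y)}$. Apply (c) to a smooth projective variety mapping onto $Y\times_XY$. It shows that the matrix comparing these two bases is locally constant on $N\times_XN$. This matrix is the identity on $F\times F$, and hence on all connected components that meet $F\times F$.

The union of these components is open and independent of $\lambda$. By properness, it contains the preimage of a neighbourhood $U$ of $x$. So every $e_\lambda$ descends to a continuous frame of $\mathcal V|_U$. Taking $\lambda=1$ proves (a).

*Factorization.* Write $e_\lambda=e_1\Phi(\cdot,\lambda)$. Consider the Banach algebra of matrix functions on $|\lambda|=1$ with absolutely convergent Fourier series. By the Cauchy estimates, $\Phi$ is a continuous map from $U$ to this algebra, and its pullback to $Y$ is smooth. Also $\Phi(x,\cdot)=I$.

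By the inverse function theorem, every element of this algebra near $I$ has a unique factorization into elements near $I$ of the form
$$\Phi=\Phi_+\Phi_-,\qquad \Phi_+=g+\sum_{k\ge1}g_k\lambda^k,\qquad \Phi_-=I+\sum_{k\ge1}m_k\lambda^{-k}.$$
The factors depend analytically on $\Phi$, and their inverses have the same form. After shrinking $U$, this applies to our $\Phi$. The functions $g$ and $m_1$ are then continuous on $U$ and smooth on $\pi^{-1}(U)$, and $g$ is invertible.

In the frame $e_1$, write $\nabla_\lambda=d+A_\lambda$ with $A_\lambda=\lambda^{-1}\Theta+A_0+\lambda\Theta'$. Flatness of $e_\lambda$ says that $d\Phi+A_\lambda\Phi=0$. Equivalently,
$$\Phi_+^{-1}(d\Phi_++A_\lambda\Phi_+)=-d\Phi_-\,\Phi_-^{-1}.$$
The right side contains only negative powers of $\lambda$. Compare the coefficients of $\lambda^{-1}$, and then the $(0,1)$-parts of the coefficients of $\lambda^0$. Since $\Theta$ has type $(1,0)$, we get
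$$g^{-1}\Theta g=-dm_1,\qquad \bar\partial g+A_0^{0,1}g=0 .$$

The second equation says that the frame $e_1g$ is $\bar\partial_E$-holomorphic. The first says that $\theta=-dm_1$ in this frame. It also shows that $dm_1$ has type $(1,0)$, so $m_1$ is holomorphic on $\pi^{-1}(U)$. Since $m_1$ is continuous on $U$ and $X$ is seminormal, $m_1$ is holomorphic on $U$. This proves (b). ∎

## 6. Semistability on a resolution, and the proof of Theorem B

**Proposition 6.1.** *Let $X$ be a normal projective variety and $\pi:Y\to X$ a projective resolution. If $(E,\theta)\in\operatorname{Higgs}(X)$, then $\pi^*(E,\theta)\in\operatorname{Higgs}(Y)$. If moreover $\pi^*(E,\theta)$ is stable, then so is $(E,\theta)$.*

*Proof.* We may assume that $n=\dim X\ge2$ and that $H$ is very ample. Put $\alpha=\pi^*H$. Let $A$ be very ample on $Y$, and put $\omega=\alpha+\varepsilon A$ for small rational $\varepsilon>0$.

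*Step 1: a filtration.* Degrees with respect to $\alpha$ ignore exceptional divisors, so $\pi^*(E,\theta)$ is $\alpha$-semistable. Choose a filtration by saturated invariant subsheaves whose quotients $G_j$ are $\alpha$-stable of degree zero.

Each $G_j$ is $\omega$-stable for small $\varepsilon$. Indeed, $G_j$ embeds in a sum of copies of some $\mathcal O(mA)$. So the numbers $c_1(G')\,\alpha^{n-1-k}A^k$ are bounded above uniformly over all subsheaves $G'\subset G_j$. If $G'$ is nonzero, invariant and of smaller rank, its $\alpha$-degree is at most $-1$. Its $\omega$-degree is then at most $-1+C\varepsilon$, with $C$ independent of $G'$. The $\omega$-degree of $G_j$ is $O(\varepsilon)$, which proves the claim.

Put $\xi_j=c_1(G_j)$. Bogomolov's inequality for semistable torsion-free Higgs sheaves ([S1], [La]) says that $(\xi_j^2-2\operatorname{rk}(G_j)\operatorname{ch}_2(G_j))\cdot\omega^{n-2}\ge0$. Summing gives
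$$2\operatorname{ch}_2(\pi^*E)\cdot\omega^{n-2}\le\sum_j\frac{\xi_j^2\cdot\omega^{n-2}}{\operatorname{rk}G_j}. \tag{3}$$

*Step 2: a Hodge index argument.* Let $\xi$ be a divisor class with $\xi\cdot\alpha^{n-1}=0$. We claim that one of the following holds:

(i) $\xi^2\cdot\omega^{n-2}<0$ for all small $\varepsilon$;

(ii) $\xi^2\cdot\omega^{n-2}=\xi\cdot\omega^{n-1}=0$ for all $\varepsilon$.

For $0\le k\le n-2$, let $T_k$ be the smooth irreducible surface cut out by $n-2-k$ general members of $|\alpha|$ and $k$ general members of $|A|$. Then $\alpha^2\cdot T_k>0$, and $\xi\cdot\alpha\cdot T_0=0$.

Suppose that $\xi\cdot\alpha\cdot T_k=0$. By the Hodge index theorem, either $\xi^2\cdot T_k<0$, or $\xi|_{T_k}$ is numerically trivial. In the second case, if $k<n-2$, then $\xi\cdot\alpha\cdot T_{k+1}=\xi\cdot A\cdot T_k=0$, and we can continue.

So either the first nonzero number $\xi^2\cdot T_k$ is negative, or $\xi$ is numerically trivial on every $T_k$. These alternatives give (i) and (ii). Together with (3), they show that
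$$\operatorname{ch}_2(\pi^*E)\cdot(\alpha+\varepsilon A)^{n-2}\le0\quad\text{for all small }\varepsilon. \tag{4}$$
This holds on every resolution and for every ample $A$.

*Step 3: equality in (4).* We show by induction on $k\le n-2$ that
$$\operatorname{ch}_2(\pi^*E)\cdot\alpha^{n-2-k}A^k=0 \tag{5}$$
for all resolutions and all ample $A$. The case $k=0$ is the hypothesis.

Suppose that (5) holds for all smaller exponents. Then the coefficient of $\varepsilon^k$ in (4) shows that the left side of (5) is at most zero. By continuity, this inequality holds for all nef $A$ on all resolutions.

Take $A$ very ample, and let $S\subset X$ be the image of the intersection of $k$ general members of $|A|$. It is irreducible of codimension $k$, meets $X_{\rm reg}$, and represents $\pi_*(A^k)$. Choose $m$ such that $\mathcal I_S(mH)$ is globally generated. Choose a resolution $\pi':Y'\to X$ with $\mathcal I_S\mathcal O_{Y'}=\mathcal O(-Q)$ invertible. Then $A'=m\pi'^*H-Q$ is base point free.

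Now $k$ general sections of $\mathcal I_S(mH)$ cut out $S$ with multiplicity one, together with a residual cycle. By Bertini's theorem, every residual component meets the locus over which $\pi'$ is an isomorphism, and the residual cycle represents $\pi'_*(A'^k)$. Thus
$$m^kH^k=\pi_*(A^k)+\pi'_*(A'^k).$$
Intersect with $\operatorname{ch}_2(E)\cdot H^{n-2-k}$. The left side gives zero, and both terms on the right are at most zero. So both vanish, which proves (5).

*Step 4: conclusion.* By (5), the left side of (3) is zero. So every $\xi_j$ satisfies (ii). Thus $\pi^*(E,\theta)$ is a successive extension of $\omega$-stable Higgs sheaves of degree zero. It is therefore $\omega$-semistable, and both its Chern numbers vanish.

By Simpson's correspondence, stability of an object of $\operatorname{Higgs}(Y)$ does not depend on the polarization. If $\pi^*(E,\theta)$ is stable, the filtration therefore has length one, and $(E,\theta)$ is $H$-stable. ∎

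**Proof of Theorem B.** Fix $\pi:Y\to X$ as in §5. Let $\mathcal C$ be the category of data $(\mathcal V,K,\eta)$ satisfying the equivalent conditions of Proposition 5.1. Its morphisms are the continuous bundle maps whose pullbacks to $Y$ are flat. By Lemma 4.2, these are also the continuous bundle maps whose pullbacks are morphisms of Higgs bundles.

*Local systems.* The frames in (a) have locally constant transition matrices. So they define a functor from $\mathcal C$ to local systems on $X$, and it is fully faithful by definition. It is essentially surjective: given a local system $L$, let $\mathcal V$ be its underlying continuous bundle and apply Theorem 4.1 to $\pi^*L$.

*Higgs bundles.* The frames in (b) have continuous transition matrices that are holomorphic on $X_{\rm reg}$. By seminormality, they make $\mathcal V$ a holomorphic bundle $E$. The local Higgs fields agree on $X_{\rm reg}$, so they glue to a section of $\operatorname{End}E\otimes\overline\Omega_X$. By GAGA, $(E,\theta)$ is algebraic.

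By Theorem 4.1, the pullback of $(E,\theta)$ to $Y$ is semistable with vanishing Chern numbers for every ample class. Passing to the limit, the same holds for $\pi^*H$. Hence $(E,\theta)\in\operatorname{Higgs}(X)$.

The resulting functor $\mathcal C\to\operatorname{Higgs}(X)$ is fully faithful, again by seminormality and GAGA. To see that it is essentially surjective, let $(E,\theta)\in\operatorname{Higgs}(X)$. Apply Proposition 6.1 on the normalization of each component, and then Theorem 4.1. This represents $\pi^*(E,\theta)$ by a Simpson datum. Condition (b) holds with $\mathcal V$ the continuous bundle underlying $E$.

Both functors preserve tensor products. Together they give the required equivalence, and by construction it pulls back to Simpson's.

*Stability.* Let $X$ be normal. A proper nonzero subrepresentation gives a proper Higgs subbundle of degree zero, so stable Higgs bundles give irreducible representations. Conversely, $\pi_1(Y)\to\pi_1(X)$ is surjective, so an irreducible representation stays irreducible on $Y$. Its Higgs bundle on $Y$ is then stable, and Proposition 6.1 shows that its Higgs bundle on $X$ is stable. ∎
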